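\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title{Projectively Induced Ricci-Flat K\"ahler Metrics Are Flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Loi, Salis and Zuddas that a Ricci-flat metric
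induced by a holomorphic immersion into $\CP^N$, $N\leq\infty$, is flat.
The result is local, holds in every dimension, and assumes no symmetry.
A trace-norm estimate for Calabi's matrix first shows that every
K\"ahler--Einstein germ in $\CP^\infty$ continues to a complete immersed
submanifold. In the Ricci-flat case we then study rescaled limits of this
continuation. Singular cones are excluded by continuing the diastasis
around a short Reeb orbit, and compact factors by a deformation argument.
The continuation theorem also shows that an Einstein germ in $\CP^\infty$
with positive Einstein constant lies in a finite-dimensional subspace.
\end{abstract}

\section{Introduction}

Let $\cH$ be a separable infinite-dimensional complex Hilbert space, and
give $\CP^\infty=\mathbb P(\cH)$ the Fubini--Study form
$\omega_{\mathrm{FS}}=i\partial\bar\partial\log|Z|^2$. We regard each
$\CP^N$ as a linear subspace. A holomorphic isometric immersion is called
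a \emph{K\"ahler immersion}, and metrics admitting one into $\CP^\infty$
are called \emph{projectively induced}. Flat $\C^n$ is an example, through
the Bargmann--Fock map
\begin{equation}\label{eq:fock}
 z\longmapsto\bigl[z^\alpha/\sqrt{\alpha!}\,\bigr]_{\alpha\in\mathbb Z_{\geq0}^n}.
\end{equation}
Conjecture~1 of Loi, Salis and Zuddas \cite{LSZ} predicts that, locally,
there is no other Ricci-flat example.

Huang \cite[Theorem~1.1]{Huang} recently treated potentials $\phi+h(s)$
on a sum of $k$ copies of a $k$th root of the canonical bundle, where
$\phi$ is a potential on the base and $s$ is the squared fibre norm. He
showed that such a metric can be Ricci-flat and projectively induced only
if it is locally the product of $\C^k$ with a Ricci-flat base. He left
open both profiles depending on the base point and the flatness of the
base. We settle these questions by proving the whole conjecture.

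\subsection{Main Result and Applications}

\begin{theorem}[Ricci-Flat Projective Rigidity]\label{thm:main}
Let $(W,g)$ be a connected Ricci-flat K\"ahler manifold of complex
dimension $n\geq1$. Suppose that, for some $c>0$, a nonempty open subset
of $(W,cg)$ has a K\"ahler immersion into $\CP^N$, $N\leq\infty$. Then
$g$ is flat and $N=\infty$. In local Euclidean coordinates for $cg$, the
immersion is \eqref{eq:fock} followed by a linear isometry into $\cH$.
\end{theorem}

The first step turns this local problem into a global one, and it works
for every Einstein constant. We write $\rho$ for the Ricci form.

\begin{theorem}[Complete Continuation]\label{thm:complete}
Let $S$ be a germ of an $n$-dimensional complex submanifold of
$\CP^\infty$ whose induced metric satisfies $\rho=\lambda\omega$. Then
$S$ is a germ of a K\"ahler immersion $F:M\to\CP^\infty$, where $M$ is a
complete connected K\"ahler--Einstein manifold. The curvature of $M$ is
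bounded, and the volumes of its unit balls are bounded below, by positive
constants depending only on $n$ and $\lambda$.
\end{theorem}

Theorem~\ref{thm:complete} is proved in Section~\ref{sec:complete}, and
Theorem~\ref{thm:main} in Section~\ref{sec:rigidity}. As applications,
Corollary~\ref{cor:bundle} treats all circle-invariant metrics on vector
bundles, and Corollary~\ref{cor:positive} reduces the case $\lambda>0$ to
finite-dimensional targets.

\subsection{Mechanism and Prior Work}

In Bochner coordinates, the Einstein equation expresses the Laplacian of
Calabi's kernel through terms of higher order. This Laplacian is a
positive kernel, so its trace norm equals its trace and controls all mixed
second derivatives. We obtain a radius of convergence independent of the
germ, and hence a complete continuation $M$.

On $M$, Calabi's diastasis is a single-valued function of two points. If
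$M$ is Ricci-flat, it is governed by a holomorphic Monge--Amp\`ere
equation. When rescalings of $M$ converge, their diastases converge near
the diagonal, and the equation propagates this convergence across
noncharacteristic hypersurfaces. On a conical limit we can follow the Reeb
flow for any time $|t|<\pi$. Single-valuedness then forbids Reeb orbits of
period less than $2\pi$, whereas every non-Euclidean Ricci-flat K\"ahler
cone with smooth link has one. Cheeger--Colding theory reduces what remains
to products of a Euclidean space and a compact manifold, which we exclude
separately.

For $N<\infty$, Theorem~\ref{thm:complete} is due to Hulin
\cite[Proposition~4.5]{Hulin96}. She also excluded compact Ricci-flat
submanifolds \cite{Hulin00}, and we use her argument in
Lemma~\ref{lem:hulin}. Arezzo, Li and Loi \cite[Corollary~1.7]{ALL}
excluded complete noncompact ones, which settles Theorem~\ref{thm:main}
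for $N<\infty$. Salis \cite{Salis} has since shown that, for $N<\infty$,
a nonzero local holomorphic Killing field forces $\lambda>0$. For
$N=\infty$, the conjecture was known for radial metrics
\cite[Theorem~1.1(3)]{ALPZ}, for cones over regular complete Sasakian
manifolds \cite{MTZ}, and for explicit families, including those of
Calabi \cite{LZZ} and Stenzel \cite{Zedda}, the Taub--NUT metric and the
resolved conifold \cite{Huang}.

Several of our tools adapt known ideas. Positivity of Taylor coefficients
controls analytic continuation in one variable in \cite{Huang,ALPZ}.
Continuation across noncharacteristic hypersurfaces is Zerner's theorem
\cite{Zerner}, studied for nonlinear equations by Tsuno \cite{Tsuno}.
Its use along families of totally real submanifolds comes from complex
scaling \cite{SZ}. Our bound on Reeb periods extends the Hilbert
polynomial argument of Kobayashi and Ochiai \cite{KO}. It uses the index
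character of \cite{MSY}, Obata's theorem as in \cite{GMSY}, and a test
function of the kind found in Logan's extremal problems \cite{GIT}. The
bound is closely related to results of McLean \cite{McLean} and of Li and
Zhou \cite{LZ1,LZ2} on Reeb orbits and minimal discrepancies. We give a
direct proof and claim no priority for its statement.
Lemma~\ref{lem:stability} is a version of Kodaira's stability theorem
\cite{Kodaira}, and the last dimension reduction is patterned on
\cite[Section~11.4]{Perelman}.

\subsection{Scope and Organization}

Ricci-flatness cannot be weakened to scalar-flatness, as the
Burns--Simanca metric shows \cite{LSZ,ALPZ}. For $\lambda<0$ there are
nonhomogeneous complete examples in $\CP^\infty$ \cite{LoiZedda11}, and
we do not attempt to classify them.

Section~\ref{sec:complete} constructs the complete continuation.
Section~\ref{sec:limits} derives the obstruction to short periods, and
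Section~\ref{sec:reeb} finds short Reeb orbits.
Section~\ref{sec:rigidity} excludes compact factors and finishes the
proof. Applications and open questions occupy
Sections~\ref{sec:applications} and~\ref{sec:directions}.

\section{Calabi's Criterion and Complete Continuation}\label{sec:complete}

To the form $i\sum g_{a\bar b}\,\dd z_a\wedge\dd\bar z_b$ we attach the
Riemannian metric $\sum g_{a\bar b}\,\dd z_a\,\dd\bar z_b$, so that
$|z|^2$ is a Euclidean potential. K\"ahler--Einstein metrics are real
analytic in holomorphic coordinates. The polarization
$\varphi(z,\zeta)$ of a real-analytic function $\varphi$ is the
holomorphic germ with $\varphi(z,\bar z)=\varphi(z)$.

\subsection{Calabi's Criterion}

We use three results of Calabi \cite{Calabi}; see also \cite{LoiZedda18}.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item A metric with real-analytic potential $\varphi$ is projectively
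induced near $0$ if and only if the matrix
$C(\ee^\varphi)=(\partial^\alpha\bar\partial^\beta\ee^\varphi(0))_{\alpha,\beta}$
is positive semidefinite.
\item A simply connected K\"ahler manifold that is projectively induced
near each point is projectively induced.
\item Two K\"ahler immersions of a connected manifold into $\CP^\infty$
differ by a unitary map between their closed linear spans.
\end{enumerate}
A change of potential or of centred coordinates acts by a congruence on
each truncation $|\alpha|,|\beta|\leq l$ of $C(\ee^\varphi)$.

Given a germ of an $n$-dimensional complex submanifold, there is an
orthogonal splitting $\cH=\C\oplus\C^n\oplus\cH'$ in which it is a graph
\begin{equation}\label{eq:graph}
 z\longmapsto[1:z:f(z)],\qquad f(0)=0,\qquad \dd f(0)=0.
\end{equation}
The $z_a$ are its Bochner coordinates. The polarized potential is
$\log K$, where
\[
 K(z,\zeta)=1+z\cdot\zeta+\langle f(z),f(\bar\zeta)\rangle.
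\]
Subscripts $a$ and $\bar b$ will denote $\partial/\partial z_a$ and
$\partial/\partial\zeta_b$. On $\{z=0\}$ and on $\{\zeta=0\}$ we have
$K=1$ and $(\log K)_{a\bar b}=\delta_{ab}$. If $\rho=\lambda\omega$, then
$\log\det((\log K)_{a\bar b})+\lambda\log K$ is a function of $z$ plus a
function of $\zeta$. It vanishes on both subspaces, so
\begin{equation}\label{eq:einstein}
 \det\bigl((\log K)_{a\bar b}\bigr)=K^{-\lambda},
 \qquad\text{that is,}\qquad
 \det\begin{pmatrix}K&K_{\bar b}\\K_a&K_{a\bar b}\end{pmatrix}
 =K^{n+1-\lambda}.
\end{equation}

\begin{lemma}[Compact Submanifolds, after Hulin]\label{lem:hulin}
Let $\Phi:Y\to\CP^\infty$ be a holomorphic immersion of a compact
connected complex manifold of dimension $d\geq1$. Then $\Phi(Y)$ spans a
finite-dimensional subspace, and the induced metric is not Ricci-flat.
\end{lemma}

\begin{proof}
The restriction map $\cH^*\to H^0(Y,\Phi^*\mathcal O(1))$ has finite rank,
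and its kernel is the annihilator of the span. This proves the first
claim. Since $\Phi^*\mathcal O(1)$ is positive, $Y$ is projective. The
Bochner coordinates at a point are quotients of linear forms, and they
define a dominant morphism $z:Y'\to\C^d$ on the complement $Y'$ of a
hyperplane section. Suppose that $\rho=0$. By \eqref{eq:einstein} and
analyticity, the volume form on the connected set $Y'$ is the pullback of
the Euclidean one. As $z(Y')$ contains a nonempty Zariski-open set, $Y$
has infinite volume, which is absurd.
\end{proof}

\subsection{A Uniform Radius of Convergence}

The following estimate does not depend on the codimension.

\begin{proposition}[Uniform Graphs]\label{prop:radius}
There is $r_0=r_0(n,\lambda)>0$ with the following property. If the germ
\eqref{eq:graph} satisfies $\rho=\lambda\omega$, then the Taylor series
of $f$ converges on the polydisc of radius $r_0$, and $|f|\leq1$ there.
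\end{proposition}

\begin{proof}
Fix an integer $L\geq2$. All constants below depend only on $n$ and
$\lambda$, and not on $L$. For a power series $u=\sum u_\alpha z^\alpha$
with scalar or Hilbert-space coefficients, put
\[
 \|u\|^2=\sum_{|\alpha|\leq L}(1+|\alpha|)^{2n}|u_\alpha|^2.
\]
Cauchy--Schwarz gives $\sum_{|\alpha|\leq L}|u_\alpha|\leq C\|u\|$.
Combining this with Young's inequality and
$(1+|\alpha+\beta|)^n\leq2^n\bigl((1+|\alpha|)^n+(1+|\beta|)^n\bigr)$, we
get $\|uv\|\leq C\|u\|\|v\|$ for scalar series.

Now consider scalar series $b(z,\zeta)$ modulo terms of degree greater
than $L$ in $z$ or in $\zeta$, with the norm
\[
 \|b\|_1=\inf\Bigl\{\sum_i\|u_i\|\|v_i\|:\ b=\sum_iu_i(z)v_i(\zeta)\Bigr\}.
\]
Then $\|bb'\|_1\leq C\|b\|_1\|b'\|_1$. Moreover, $\|b\|_1$ is the trace
norm of the coefficient matrix of $b$ in the normalized monomial basis.
For Hilbert-valued series $u,v$ we therefore have
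\begin{equation}\label{eq:trace}
 \|\langle u(z),v(\bar\zeta)\rangle\|_1\leq\|u\|\|v\|,
 \qquad
 \|\langle u(z),u(\bar\zeta)\rangle\|_1=\|u\|^2.
\end{equation}
The equality holds because the second matrix is positive semidefinite with
trace $\|u\|^2$.

For $r>0$ set
\[
 f_r(z)=r^{-1}f(rz),\qquad
 k=\langle f_r(z),f_r(\bar\zeta)\rangle,\qquad
 x(r)=\sum_a\|\partial_af_r\|^2,
\]
where derivatives are always taken before truncating. Since
$f=O(|z|^2)$, the function $x$ is a polynomial in $r$ with $x(0)=0$, and
$\|f_r\|^2\leq Cx(r)$. By \eqref{eq:trace}, with the equality applied to
$u=(\partial_1f_r,\ldots,\partial_nf_r)$,
\begin{equation}\label{eq:bounds}
 \|k\|_1+\|k_a\|_1+\|k_{\bar b}\|_1+\|k_{a\bar b}\|_1\leq Cx(r),
 \qquad
 \Bigl\|\sum_ak_{a\bar a}\Bigr\|_1=x(r).
\end{equation}
Put $Q=z\cdot\zeta+k$, so that $K(rz,r\zeta)=1+r^2Q$. Equation
\eqref{eq:einstein} becomes
\begin{equation}\label{eq:scaled}
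 \det(\delta_{ab}+k_{a\bar b})-1
 =\bigl((1+r^2Q)^{n+1-\lambda}-1\bigr)
 -r^2\det\begin{pmatrix}Q&Q_{\bar b}\\Q_a&Q_{a\bar b}\end{pmatrix}.
\end{equation}
Suppose that $x(r)\leq1$. The left side is $\sum_ak_{a\bar a}$ plus a sum
of products of at least two entries $k_{a\bar b}$, and these products have
norm at most $Cx(r)^2$. By the binomial series, the right side has norm at
most $Cr^2$ when $r\leq r_1(n,\lambda)$. Thus \eqref{eq:bounds} gives a
constant $C_1\geq1$ such that
\[
 x(r)\leq C_1\bigl(x(r)^2+r^2\bigr)
 \qquad\text{whenever }r\leq r_1\text{ and }x(r)\leq1.
\]
Let $r_2=\min\{r_1,1/(4C_1)\}$. The inequality forbids the value
$x(r)=1/(2C_1)$ on $[0,r_2]$. By continuity, $x(r_2)<1$. Letting
$L\to\infty$, we obtain $\sum_\alpha r_2^{|\alpha|-1}|f_\alpha|\leq C$.
Take $r_0=\min\{r_2,1/C\}$.
\end{proof}

\subsection{The Complete Continuation}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
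Consider the set of all germs of $n$-dimensional complex submanifolds of
$\CP^\infty$. Each graph \eqref{eq:graph} gives an injective chart on this
set, which sends $z$ to the germ of the graph at $[1:z:f(z)]$. The
resulting complex manifold is Hausdorff. Indeed, two germs that cannot be
separated have the same centre and tangent space. They are then graphs
over one polydisc which agree on an open subset, so they coincide.

Let $M$ be the component containing $S$, and let $F$ send a germ to its
centre. Then $F$ is a holomorphic immersion, and by analyticity the
induced metric satisfies $\rho=\lambda\omega$ everywhere. By
Proposition~\ref{prop:radius}, each $p\in M$ is the centre of a chart
defined on the polydisc of radius $r_0$, with potential
$\log(1+|z|^2+|f|^2)$ and $|f|\leq1$. In this chart the metric is at least
$(1+|z|^2+|f|^2)^{-2}|\dd z|^2$. On the polydisc of radius $r_0/2$,
Cauchy's estimates bound the metric and each of its derivatives. This
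gives the curvature and volume bounds. It also gives $\delta>0$,
independent of $p$, such that the closed ball of radius $\delta$ about $p$
is compact. Hence $M$ is complete.
\end{proof}

\section{The Diastasis on Rescaled Limits}\label{sec:limits}

From now until the end of Section~\ref{sec:rigidity}, $F:(M,g,J)\to\CP^\infty$
is a continuation given by Theorem~\ref{thm:complete} with $\lambda=0$.
We show that the global diastasis of $M$ restricts its rescaled limits.

\subsection{Smooth Limits and Two-Point Functions}

A connected K\"ahler manifold $(V,g_V,J_V)$, possibly incomplete, is a
\emph{smooth limit} of $M$ if there are numbers $\varepsilon_j>0$, an
increasing open exhaustion $V_j$ of $V$, and local diffeomorphisms
$\iota_j:V_j\to M$ such that
\[
 \varepsilon_j\iota_j^*g\to g_V,\qquad \iota_j^*J\to J_V
 \qquad\text{in }C^\infty_{\mathrm{loc}}.
\]
A smooth limit is Ricci-flat, and its connected covering spaces are again
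smooth limits.

Near any point of $V$ we can choose holomorphic coordinates and potentials
$\varphi_j$ for the $j$th structure that converge smoothly to coordinates
and a potential $\varphi$ for $V$. This follows from the
Newlander--Nirenberg theorem with parameters \cite{NW} and the local
$\partial\bar\partial$-lemma. Ricci-flatness gives
$\det((\varphi_j)_{a\bar b})=|h_j|^2$ with $h_j$ holomorphic and
convergent. Replacing the first coordinate by a primitive of $h_j$, we
arrange that
\begin{equation}\label{eq:unimodular}
 \det((\varphi_j)_{a\bar b})=\det(\varphi_{a\bar b})=1.
\end{equation}
We call these \emph{adapted charts}. Locally uniform convergence to a
continuous function can be tested in them.

The diastasis of a real-analytic K\"ahler metric is defined near the
diagonal by
\[
 D(z,w)=\varphi(z)+\varphi(w)-2\re\varphi(z,\bar w).
\]
Take coordinates $z,w$ and potentials $\varphi,\varphi'$ on the two
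factors, and put $\zeta=\bar w$. For a Ricci-flat metric, polarizing
\eqref{eq:unimodular} shows that
\begin{equation}\label{eq:two-point}
 \begin{gathered}
 \varphi(z)+\varphi'(w)-D\ \text{ is pluriharmonic in }(z,\zeta),\\
 |\det(\partial_{z_a}\partial_{\zeta_b}D)|^2
 =\det(\varphi_{a\bar b})(z)\,\det(\varphi'_{a\bar b})(w).
 \end{gathered}
\end{equation}
Both statements are independent of the choices, and both persist under
analytic continuation of $D$.

On $M$, in terms of local holomorphic lifts $\widehat F$ of $F$, the
diastasis is the globally defined function
\[
 D_M(x,y)=-\log
 \frac{|\langle\widehat F(x),\widehat F(y)\rangle|^2}
      {|\widehat F(x)|^2\,|\widehat F(y)|^2}\in[0,\infty].
\]
It is finite outside an analytic hypersurface of $M\times\overline M$.
The complement is connected, so \eqref{eq:two-point} holds wherever $D_M$
is finite. For a smooth limit, put
$D_j=\varepsilon_jD_M\circ(\iota_j\times\iota_j)$. Then $D_j$ satisfies
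\eqref{eq:two-point} for the $j$th structure wherever it is finite, and
\begin{equation}\label{eq:global}
 \exp(-D_j/\varepsilon_j)
 \ \text{ is real analytic on each product of adapted charts.}
\end{equation}

The diastasis of $V$ may be multivalued. In the \'etal\'e space of germs
of real-analytic functions on $V\times V$, let $\cU$ be the component
containing its germs along the diagonal. This is a Hausdorff complex
manifold, with a local biholomorphism $\pi:\cU\to V\times\overline V$,
the pulled-back product metric, and a tautological function
$D:\cU\to\R$. Write $e_0:V\to\cU$ for the diagonal, and define the open
set
\[
 \cG=\{q\in\cU:\ D_j\circ\pi\to D\text{ uniformly near }q\}.
\]
A point of $\cG$ is a germ of $\lim D_j$, so
\begin{equation}\label{eq:injective}
 \pi\text{ is injective on }\cG.
\end{equation}

By \eqref{eq:two-point}, the matrix
$G=(-\partial_{z_a}\partial_{\zeta_b}D)$ is invertible on $\cU$. For a
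real covector $\eta$ with $(1,0)$-part
$\sum a_i\,\dd z_i+\sum b_i\,\dd\zeta_i$, put
\[
 \sigma(\eta)=b^{\mathsf T}G^{-1}a.
\]
This number does not depend on the coordinates on either factor. We call
$\eta$ \emph{noncharacteristic} if $\sigma(\eta)\neq0$.

\subsection{Propagation of Convergence}

The starting point is a uniform form of analytic elliptic regularity,
which we prove by the parameter trick; compare \cite{Angenent}.

\begin{lemma}[Convergence Near the Diagonal]\label{lem:diagonal}
The diagonal $e_0(V)$ is contained in $\cG$.
\end{lemma}

\begin{proof}
Work in adapted charts on a closed ball $\overline B\subset\R^{2n}$ about
$0$. Choose $\chi\in C_c^\infty(B)$ with $\chi(0)=1$, and let
$\tau_a(x)=x+\chi(x)a$ for small $a\in\R^{2n}$. Pulling back the
constant-coefficient equation \eqref{eq:unimodular} by $\tau_a$ gives an
equation $\mathcal F(a,v)=0$, which is solved by
$v=\varphi_j\circ\tau_a$. It is polynomial in the derivatives of $v$ and
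rational in $a$. Hence $\mathcal F$ extends holomorphically to small
$a\in\C^{2n}$ and $v\in C^{2,1/2}(\overline B,\C)$.

The derivative of $v\mapsto(\mathcal F(0,v),v|_{\partial B})$ at $\varphi$
is the Dirichlet problem for the Laplacian of $g_V$, and is invertible.
For $(a,b)$ near $(0,\varphi|_{\partial B})$, the implicit function
theorem gives a unique solution $v(a,b)$ near $\varphi$ with boundary
value $b$, depending holomorphically on $(a,b)$. By uniqueness,
\[
 \varphi_j(a)=v(a,\varphi_j|_{\partial B})(0)
\]
for large $j$ and real $a$ in a fixed neighbourhood of $0$. Thus the
polarizations of the $\varphi_j$ extend to a fixed polydisc and converge
there to that of $\varphi$. By \eqref{eq:global}, the formula for the
diastasis represents $D_j$ on all of this polydisc.
\end{proof}

The next lemma is a version of Zerner's theorem for sequences of
solutions.

\begin{lemma}[Crossing a Hypersurface]\label{lem:crossing}
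Let $\varrho$ be a smooth real function near $q\in\cU$ such that
$\varrho(q)=0$ and $\dd\varrho(q)$ is noncharacteristic. If
$\{\varrho<0\}\subset\cG$ near $q$, then $q\in\cG$.
\end{lemma}

\begin{proof}
Choose adapted charts at both components of $\pi(q)$, and write
$D=\varphi+\varphi'-2\re\Psi$ with $\Psi$ holomorphic near $q$. Take
complex affine coordinates $(t,x)\in\C\times\C^{2n-1}$ on
$(z,\zeta)$-space, centred at $q$, with $\dd\varrho(q)=\re\dd t$. For
small $R>0$, the ball $B=\{|t+R|^2+|x|^2<R^2\}$ lies in $\cG$. On each
smaller concentric ball and for large $j$,
\begin{equation}\label{eq:Dj}
 D_j=\varphi_j+\varphi_j'-2\re\Psi_j
\end{equation}
with $\Psi_j$ holomorphic. After we normalize the imaginary parts at the
centre, $u_j=\Psi_j-\Psi$ tends to zero locally uniformly on $B$.

By \eqref{eq:unimodular} and \eqref{eq:two-point}, the holomorphic
functions $\det(\partial_z\partial_\zeta\Psi_j)$ and $\det G$ have modulus
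one. They are therefore constants $c_j$ and $c$, with $c_j\to c$. So $u_j$
solves
\[
 \det(G+\partial_z\partial_\zeta u)=c_j.
\]
The derivative $u_{tt}$ multiplies a matrix of rank one, so the left side
is affine in $u_{tt}$. At $q$ and $u=0$, its coefficient is
$4c\,\sigma(\dd\varrho(q))\neq0$. Near this point the equation takes the
form
\[
 u_{tt}=H(t,x,u_{tx},u_{xx},c_j-c),
\]
where $H$ is holomorphic and bounded by a constant $C_0$ on a polydisc of
radius $2R_0\leq2$ about the origin.

We recall the Cauchy--Kovalevskaya theorem in the form given by the method
of majorants. There are $\kappa\in(0,1)$ and $C_1$, depending only on
$n,R_0,C_0$, with the following property. If $\widetilde H$ is holomorphic
and bounded by $C_0$ on the polydisc of radius $R_0$, then the unique
holomorphic germ solving
\begin{equation}\label{eq:CK}
 v_{\tau\tau}=\widetilde H(\tau,y,v_{\tau y},v_{yy}),
 \qquad v=v_\tau=0\quad\text{on }\tau=0,
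\end{equation}
extends to the polydisc $\Delta$ of radius $\kappa$, where $|v|\leq C_1$.

Substitute $t=\ell(\tau-\kappa/2)$, $x=\ell y$ and $u_j=\ell^2v_j$. This
leaves second derivatives unchanged. On the compact set
$\{\tau=0,\ |y_i|\leq2\}$ we have $t=-\ell\kappa/2$ and
$|x|^2=O(\ell^2)$. Fix $\ell>0$ so small that this set lies in $B$, and
that the unit polydisc in $(\tau,y)$ lies well inside the charts and the
domain of $H$. Then
\[
 p_j(\tau,y)=v_j(0,y)+\tau\,\partial_\tau v_j(0,y)
\]
tends to zero with all derivatives on the unit polydisc. For large $j$,
the germ $v_j-p_j$ thus solves a problem of the form \eqref{eq:CK}.

It follows that the $v_j$ extend to $\Delta$ and are uniformly bounded
there. They tend to zero near the centre, so by Vitali's theorem they tend
to zero locally uniformly on $\Delta$. By \eqref{eq:global}, the identity
\eqref{eq:Dj} continues to all of $\Delta$. Hence $\Delta\subset\cG$.
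Finally, $q$ is the point $(\kappa/2,0)$ of $\Delta$.
\end{proof}

\begin{lemma}[Deforming the Diagonal]\label{lem:sweep}
Let $e_s:V\to\cU$, $0\leq s\leq1$, be a smooth family of embeddings that
starts at the diagonal and equals $e_0$ outside a fixed compact set. If
every nonzero real conormal of every $e_s(V)$ is noncharacteristic, then
$e_1(V)\subset\cG$.
\end{lemma}

\begin{proof}
Choose a compact set $S\subset V$ with $e_s=e_0$ outside its interior.
Suppose that the conclusion fails, and put
$\delta(s)=\dist(e_s(S),\cU\setminus\cG)$. By Lemma~\ref{lem:diagonal},
$\delta(0)>0$ and $\delta(1)=0$. So $\delta$ takes arbitrarily small
positive values.

The union of the sets $e_s(S)$ is compact. When $\delta(s)>0$ is small
enough, it is therefore less than the injectivity radius at each point of
this union, and it is the length of a geodesic from some $e_s(v)$ to some
$q\notin\cG$. If also $\delta(s)<\delta(0)$, then $v$ is interior to $S$,
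so the geodesic is normal to $e_s(V)$. The function
$\varrho=\dist(e_s(v),\cdot)-\delta(s)$ is smooth near $q$, and
$\{\varrho<0\}\subset\cG$. Its differential at $q$ is the parallel
transport of a unit conormal along the geodesic. The unit conormals over
$[0,1]\times S$ form a compact set on which $\sigma\neq0$. Hence
$\dd\varrho(q)$ is noncharacteristic when $\delta(s)$ is small. This
contradicts Lemma~\ref{lem:crossing}.
\end{proof}

\subsection{The Period Obstruction}

By a \emph{K\"ahler cone} we mean a K\"ahler manifold
$C^\circ=(0,\infty)\times\Sigma$ with metric $\dd r^2+r^2g_\Sigma$, where
the link $\Sigma$ is a closed connected manifold. Since
$\nabla(r\partial_r)$ is the identity, $r^2$ is a potential, and the Reeb
field $\xi=J(r\partial_r)$ is a holomorphic Killing field of length $r$.
Let $R_t$ be its flow. A \emph{short Reeb orbit} is an orbit fixed by
$R_T$ for some $T\in(0,2\pi)$.

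\begin{proposition}[No Short Periods]\label{prop:period}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\C^m\times C^\circ$ is a smooth limit of $M$, where $C^\circ$ is
a K\"ahler cone, then $C^\circ$ has no short Reeb orbit.
\item If a complete flat manifold $\C^n/\Gamma$ is a smooth limit of $M$,
then $\Gamma$ is trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $V=\C^m\times C^\circ$, with $R_t$ acting on the second factor.
Let $P(p,p')$ be the polarization of $r^2$. It is defined near the
diagonal, and is holomorphic in $p$ and antiholomorphic in $p'$.
Polarizing the identity $\xi^{1,0}(r^2)=ir^2$ gives
$P(R_tp,p')=\ee^{it}P(p,p')$ for small $t$. For $t\in\R$ and $v\in V$, let
$\Lambda(t,v)$ be the germ at $(R_tv,v)$ of the function
\begin{equation}\label{eq:branch}
 \bigl((x,p),(x',p')\bigr)\longmapsto
 |x-x'|^2+r(p)^2+r(p')^2-2\re\bigl(\ee^{it}P(R_{-t}p,p')\bigr).
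\end{equation}
A small change of $t$ does not alter this function. Thus $\Lambda$ is a
smooth map $\R\times V\to\cU$, and $\Lambda(0,\cdot)=e_0$.

Let $\theta\in C_c^\infty(V)$ satisfy $|\theta|\leq\theta_0<\pi$, and put
$e_s(v)=\Lambda(s\theta(v),v)$. Fix $s$ and $v$, and write
$t=s\theta(v)$. Choose product coordinates $w$ that are unitary at $v$,
and use $z=w\circ R_{-t}$ near $R_tv$. By \eqref{eq:branch},
\[
 G=\operatorname{diag}(I_m,\ee^{it}I_{n-m})\qquad\text{at }e_s(v).
\]
Identify the cotangent spaces at $R_tv$ and $v$ by $R_t$. A real covector
$\eta=(\alpha,\beta)$ is conormal to $e_s(V)$ exactly when
$\beta=-\alpha-s\,\alpha(\xi)\,\dd\theta$. In the notation defining
$\sigma$, this gives $|b+\bar a|\leq|\xi|\,|\dd\theta|\,|a|$. Split
$a=(a',a'')$ according to the two factors of $V$. Then
\begin{equation}\label{eq:symbol}
 |\sigma(\eta)|
 \geq\bigl||a'|^2+\ee^{-it}|a''|^2\bigr|-|\xi|\,|\dd\theta|\,|a|^2
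 \geq\bigl(\cos(\theta_0/2)-|\xi|\,|\dd\theta|\bigr)|a|^2.
\end{equation}

Suppose that $R_Tp_0=p_0$, where $0<T<2\pi$. After a dilation,
$r(p_0)=1$. Put $v_0=(0,p_0)$. Let $\chi:\R\to[0,1]$ be smooth, supported
in $[-1,1]$ and equal to one near $0$. Take
\[
 \theta=\pm\frac T2\,\chi\Bigl(\frac{\log r}{L}\Bigr)
 \chi\Bigl(\frac{|x|}{L\ee^L}\Bigr),\qquad \theta_0=\frac T2.
\]
Then $|\xi|\,|\dd\theta|=O(1/L)$. For large $L$, \eqref{eq:symbol} and
Lemma~\ref{lem:sweep} show that both germs $\Lambda(\pm T/2,v_0)$ lie in
$\cG$. They lie over the same point of $V\times V$, so they are equal by
\eqref{eq:injective}. But along the curve
$\tau\mapsto(R_{T/2+\tau}v_0,v_0)$ they restrict to
$2-2\cos(\tau\pm T/2)$. The derivatives at $\tau=0$ are
$\pm2\sin(T/2)$, which are distinct. This is a contradiction.

(ii) Compose the maps $\iota_j$ with the covering map, so that $V=\C^n$
becomes a smooth limit. Here $\cU=V\times\overline V$, $D=|z-w|^2$ and
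$G=I$. For $\gamma\in\Gamma$, let $\xi$ be the constant vector
$\gamma(0)$. Choose $\theta\in C_c^\infty(V)$ with $\theta(0)=1$ and
$|\xi|\,|\dd\theta|\leq1/2$, and put $e_s(v)=(v+s\theta(v)\xi,v)$. The
computation above gives $|\sigma(\eta)|\geq|a|^2/2$ on conormals. Hence
$(\xi,0)\in\cG$, and $D_j(\xi,0)\to|\xi|^2$. On the other hand,
$\iota_j(\xi)=\iota_j(0)$, so $D_j(\xi,0)=0$. Thus $\gamma(0)=0$, and
$\gamma$ is the identity because $\Gamma$ acts freely.
\end{proof}

\section{Short Reeb Orbits}\label{sec:reeb}

We now show that Proposition~\ref{prop:period}(i) excludes every
non-Euclidean cone. This section makes no use of projective immersions.

The link of a Ricci-flat cone of real dimension $l+1\geq3$ has Ricci
curvature $l-1$. A harmonic function that is homogeneous of degree one
restricts to an eigenfunction on the link with eigenvalue $l$. So Obata's
theorem \cite{Obata} gives the following fact.
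\begin{enumerate}[label=\textup{(O)}]
\item If such a cone has closed connected link and carries a nonzero
harmonic function homogeneous of degree one, then the link is the unit
sphere.
\end{enumerate}

\begin{proposition}[Existence of a Short Orbit]\label{prop:reeb}
A Ricci-flat K\"ahler cone $C^\circ$ of complex dimension $d\geq2$ has a
short Reeb orbit, unless its link $\Sigma$ is the unit sphere.
\end{proposition}

\begin{proof}
Assume that there is no short orbit. We first treat the case in which
$\Sigma$ is simply connected.

\emph{Step 1: the Hilbert series.}
Adding a vertex $o$ makes $C^\circ$ a normal affine variety. Its
coordinate ring $A$ is generated by finitely many holomorphic functions
that are homogeneous in $r$ of positive real degrees $\mu_i$; see
\cite{vC,CS}. Write $A=\bigoplus_{\mu\geq0}A_\mu$ for the decomposition by
degree, and put $m_\mu=\dim A_\mu$. The flow $R_s$ acts on $A_\mu$ by
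$\ee^{is\mu}$. We have $m_0=1$, and $\sum_{\mu\leq x}m_\mu=O(x^d)$ as
$x\to\infty$ because $\dim A=d$. By the Hilbert--Serre theorem,
\[
 H(t)=\sum_\mu m_\mu\ee^{-t\mu}\qquad(\re t>0)
\]
is a finite sum of exponentials divided by $\prod_i(1-\ee^{-t\mu_i})$. It
is thus meromorphic on $\C$, with poles only on the imaginary axis. The
pole at $0$ has order at most $d$.

Let $0<|s|<2\pi$, and consider the generators with $\ee^{is\mu_i}\neq1$.
A common zero of these is fixed by $R_s$, so it is the vertex. By the
graded Nakayama lemma, $A$ is a finite module over the subalgebra they
generate. We may therefore write $H$ using only these generators in the
denominator. Consequently,
\begin{equation}\label{eq:nopole}
 H\text{ is holomorphic at }is\qquad\text{for }0<|s|<2\pi.
\end{equation}

Since $C^\circ$ is simply connected and Ricci-flat, it has a parallel
holomorphic volume form $\Omega$. This form has degree $d$ and is square
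integrable near $o$. By the criterion of Laufer and Burns
\cite{Laufer,Burns}, $o$ is at worst a rational singularity. Hence $A$ is
Cohen--Macaulay, with canonical module $A\Omega$. Stanley's reciprocity
theorem \cite[Section~4]{Stanley} says that the canonical module of such
a ring has Hilbert series $(-1)^dH(-t)$. (Its proof, by dualizing a graded
free resolution, applies to positive real degrees.) Therefore
\begin{equation}\label{eq:reciprocity}
 h(-t)=(-1)^dh(t),\qquad\text{where }h(t)=\ee^{-td/2}H(t).
\end{equation}

\emph{Step 2: all degrees are integers.}
Consider the tempered measure
\[
 \nu=\sum_\mu m_\mu
 \bigl(\delta_{\mu+d/2}+(-1)^{d+1}\delta_{-\mu-d/2}\bigr)
\]
on $\R$. For $\epsilon>0$, \eqref{eq:reciprocity} gives
\[
 \int\ee^{-isx-\epsilon|x|}\,\dd\nu(x)=h(is+\epsilon)-h(is-\epsilon).
\]
The same formula holds with $\nu$ replaced by $x^{k-1}\dd x/(k-1)!$ and
$h$ by $t^{-k}$. Subtract the principal part of $h$ at $0$, use
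\eqref{eq:nopole}, and let $\epsilon\to0$. We find a polynomial $P$ of
degree less than $d$ such that the Fourier transform of $\nu-P\,\dd x$
vanishes on $(-2\pi,2\pi)$.

Put $x_k=d/2-k$ for $0\leq k\leq d$, and
\[
 \psi(x)=\frac{\sin^2\pi(x-d/2)}{\prod_{k=0}^d(x-x_k)}.
\]
This is an entire function of exponential type $2\pi$ and parity
$(-1)^{d+1}$, and $|\psi(x)|\leq C(1+|x|)^{-d-1}$ on $\R$. By the
Paley--Wiener theorem, its Fourier transform is supported in
$[-2\pi,2\pi]$. Choose a Schwartz function $\chi$ with $\chi(0)=1$ and
Fourier transform supported in $[-1,1]$. For $0<\epsilon<1/2$, the
function $\psi((1-\epsilon)x)\chi(\epsilon x)$ is Schwartz, and its
Fourier transform has compact support in $(-2\pi,2\pi)$. It is therefore
annihilated by $\nu-P\,\dd x$. The weight $(1+|x|)^{-d-1}$ is integrable
for both $|\nu|$ and $|P|\,\dd x$, so dominated convergence gives
\[
 \int\psi\,\dd\nu=\int\psi P\,\dd x.
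\]
By partial fractions, $\psi P$ is a linear combination of the functions
$\sin^2\pi(x-x_k)/(x-x_k)$. Each is odd about $x_k$ and tends to zero at
infinity, so its integral over $[-L,L]$ tends to zero as $L\to\infty$.
Hence
\[
 0=\int\psi\,\dd\nu
 =2\sum_{\mu>0}\frac{m_\mu\sin^2\pi\mu}{\mu(\mu+1)\cdots(\mu+d)}.
\]
All terms are nonnegative, so $m_\mu=0$ unless $\mu$ is an integer.

\emph{Step 3: the link is round.}
Now $H$ is a rational function of $q=\ee^{-t}$ whose finite poles lie on
the unit circle. By \eqref{eq:nopole}, $H=p(q)/(1-q)^d$ for a polynomial
$p$ with $p(0)=1$. Equation \eqref{eq:reciprocity} reads $p(1/q)=p(q)$, so
$p=1$. Thus $m_1=d>0$. Holomorphic functions are harmonic, and (O) shows
that $\Sigma$ is the unit sphere.

In general, the universal cover of $\Sigma$ is compact by Myers' theorem,
and its cone has no short orbit either. So
$C^\circ=(\C^d\setminus\{0\})/\Gamma$ for a finite group
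$\Gamma\subset U(d)$. A nontrivial element of $\Gamma$ would have an
eigenvalue $\ee^{iT}$ with $0<T<2\pi$, and an eigenvector would give a
short orbit. Hence $\Gamma$ is trivial.
\end{proof}

\section{Rigidity of Ricci-Flat Submanifolds}\label{sec:rigidity}

We first classify the smooth limits of $M$ that are products of a
Euclidean space and a compact manifold. A dimension reduction then proves
Theorem~\ref{thm:main}.

\subsection{Compact Factors}

Suppose that a complete Ricci-flat K\"ahler manifold $X$ is isometric to
$\R^k\times X'$ with $X'$ compact. By Cheeger and Gromoll \cite{CG}, its
universal cover is the product of a Euclidean space and a compact simply
connected manifold $Y$. The parallel vector fields span the Euclidean
factor, so the complex structure preserves both factors. Thus, as K\"ahler
manifolds,
\begin{equation}\label{eq:cover}
 \widetilde X=\C^m\times Y,\qquad H^{0,1}(Y)=0.
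\end{equation}

\begin{lemma}[Scarcity of Compact Submanifolds]\label{lem:scarce}
The union of all immersed compact complex submanifolds of $M$ of positive
dimension has empty interior.
\end{lemma}

\begin{proof}
By the bounds in Theorem~\ref{thm:complete} and the Einstein equation,
every sequence $(M,g,J,p_j)$ has a subsequence converging smoothly to a
complete pointed Ricci-flat K\"ahler manifold. A pointed limit of such
limits is again one. Among them choose $X=\R^k\times X'$ with $k$ maximal.
If $X'$ were noncompact, moving the base point along a ray would produce a
line in the limit of $X'$. The splitting theorem \cite{CG} would then
contradict maximality. So $X'$ is compact, and \eqref{eq:cover} applies.

These limits involve no rescaling. In adapted charts, the matrices
$C(\ee^{\varphi_j})$ are therefore positive semidefinite, and they
converge entrywise to $C(\ee^\varphi)$. By (C1) and (C2), $\widetilde X$
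is projectively induced, and so is $Y$. By Lemma~\ref{lem:hulin}, $Y$ is a
point. Hence $X$ is flat. Every truncation $|\alpha|,|\beta|\leq l$ of
$C(\ee^\varphi)$ is then positive definite, since this holds for
$\varphi=|z|^2$.

For fixed $l$ and large $j$, the same truncation of $C(\ee^{\varphi_j})$
is positive definite. It is the Gram matrix of the vectors
$\partial^\alpha\widehat F$, $|\alpha|\leq l$, for a suitable lift
$\widehat F$. The set $Z_l\subset M$ on which these vectors are linearly
dependent does not depend on coordinates or lifts. It is thus a proper
closed real-analytic subset, and is nowhere dense.

Let $p$ lie on an immersed compact submanifold of positive dimension.
Choose coordinates at $p$ whose first axis lies in that submanifold. By
Lemma~\ref{lem:hulin}, the vectors $\partial_1^i\widehat F(p)$, $i\geq0$,
span a finite-dimensional space. So $p\in\bigcup_lZ_l$, and this union has
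empty interior by Baire's theorem.
\end{proof}

A compact factor in a rescaled limit would produce too many compact
submanifolds. We need Kodaira's stability theorem for smooth perturbations
of the complex structure, so we include a proof.

\begin{lemma}[Stability of Compact Fibres]\label{lem:stability}
Let $Y$ be a compact connected K\"ahler manifold of positive dimension
with $H^{0,1}(Y)=0$, and let $B\subset\C^m$ be the unit ball. Let $J'$ be
a smooth integrable complex structure on $\overline B\times Y$ that is
sufficiently $C^5$-close to the product structure $J_0$. Then the union of
the compact $J'$-complex submanifolds diffeomorphic to $Y$ has nonempty
interior.
\end{lemma}

\begin{proof}
We may assume that $m\geq1$. For a complex covector $\alpha$ on the
product, put $\alpha_{J'}=\frac12(\alpha-i\,\alpha\circ J')$. Forms on $Y$
are regarded as forms on the product. Let $u:Y\to B$ be small in
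$C^{2,1/2}$, and let $\gamma(y)=(u(y),y)$. The covectors $\gamma^*(c_{J'})$
with $c\in\Lambda^{1,0}Y$ form a subbundle $E$ close to $\Lambda^{1,0}Y$,
which is therefore complementary to $\Lambda^{0,1}Y$. So there are unique
$(1,0)$-forms $c^1,\ldots,c^m$ on $Y$ such that the forms
\[
 \theta^a=(\dd z_a-c^a)_{J'}
 \qquad\text{satisfy}\qquad
 \beta^a:=\gamma^*\theta^a\in\Lambda^{0,1}Y.
\]
Both $c$ and $\beta$ are smooth pointwise functions of $J'\circ\gamma$ and
$\dd u$. For $J'=J_0$ they are $\partial u$ and $\bar\partial u$. If
$\beta=0$, each tangent space of the graph is the common kernel of $m$
independent $(1,0)$-forms, so the graph is $J'$-complex.

These definitions make sense for every endomorphism field $J'$ near $J_0$.
Fix $y_0\in Y$. The map $(J',u)\mapsto(\bar\partial^*\beta,u(y_0))$ is of
class $C^1$ on a neighbourhood of $(J_0,0)$ in $C^5\times C^{2,1/2}$. Its
first component takes values in the $C^{0,1/2}$ functions of mean zero.
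The derivative in $u$ at $(J_0,0)$ is the isomorphism
$u\mapsto(\bar\partial^*\bar\partial u,u(y_0))$. For $J'$ near $J_0$ and
small $b\in\C^m$, we obtain solutions $u_b$ of
\[
 \bar\partial^*\beta=0,\qquad u_b(y_0)=b,
\]
which are of class $C^1$ in $b$. The map $(b,y)\mapsto(u_b(y),y)$ has
invertible differential at $(0,y_0)$. So these graphs cover an open set,
and it remains to show that $\beta=0$.

Let $\epsilon$ denote quantities tending to zero as $(J',b)\to(J_0,0)$.
The form $\theta^a-\dd z_a$ is small in $C^1$, so
$|\dd\theta^a|\leq\epsilon$. By integrability, $\dd\theta^a$ has no
$(0,2)$-part for $J'$. The $\theta^l$ and the covectors $c_{J'}$,
$c\in\Lambda^{1,0}Y$, span the $(1,0)$-covectors of $J'$. Pulling back by
$\gamma$, we get
\[
 \dd\beta^a\equiv\sum_l\eta^a_l\wedge\beta^l
 \pmod{E\wedge\Lambda^1Y},\qquad|\eta^a_l|\leq\epsilon.
\]
The projection onto $\Lambda^{0,2}Y$ along $E\wedge\Lambda^1Y$ is
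$\epsilon$-close to the standard one. Hence
$|\bar\partial\beta|\leq\epsilon(|\beta|+|\nabla\beta|)$. Since
$H^{0,1}(Y)=0$ and $\bar\partial^*\beta=0$, Hodge theory gives
\[
 \|\beta\|_{W^{1,2}}\leq C\|\bar\partial\beta\|_{L^2}
 \leq C\epsilon\|\beta\|_{W^{1,2}}.
\]
Thus $\beta=0$ once $\epsilon$ is small.
\end{proof}

\begin{proposition}[No Compact Factors]\label{prop:compact}
Let $X$ be a smooth limit of $M$ that is isometric to $\R^k\times X'$ with
$X'$ compact. Then $X=\C^n$.
\end{proposition}

\begin{proof}
The cover \eqref{eq:cover} is also a smooth limit. If $\dim Y>0$, apply
Lemma~\ref{lem:stability} to $J'=\iota_j^*J$ for large $j$. The map
$\iota_j$ is a local biholomorphism for this structure, so the conclusion
contradicts Lemma~\ref{lem:scarce}. Hence $X$ is flat, and
Proposition~\ref{prop:period}(ii) applies.
\end{proof}

\subsection{Completion of the Rigidity Proof}

Let $\cC$ be the class of pointed Gromov--Hausdorff limits of sequences
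$(M,\varepsilon_jg,p_j)$, $\varepsilon_j>0$, for which the volumes of the
unit balls about $p_j$ have a positive lower bound. It contains $M$. We
use the following results on noncollapsed limits of complete Ricci-flat
manifolds.
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item Volumes of balls converge to their $2n$-dimensional Hausdorff
measures, which satisfy the Bishop--Gromov inequality
\cite{Colding,CC97}. In particular, by a diagonal argument, $\cC$ is
closed under rescaling, change of base point, and noncollapsed pointed
limits.
\item The splitting theorem holds for spaces in $\cC$. Their tangent cones
are metric cones. So are their tangent cones at infinity when the volume
growth is Euclidean \cite{CC96,CC97}.
\item Call a point regular if some tangent cone there is $\R^{2n}$. The
regular set is an open smooth Ricci-flat manifold, on which the
convergence is smooth \cite{Anderson}, \cite[Section~7]{CC97}. Its
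complement has Hausdorff codimension at least four \cite{CN}.
\end{enumerate}
The complex structures are parallel, so a subsequence of them converges on
the regular set. Each connected open subset of the regular set thus
becomes a smooth limit of $M$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:complete} to a germ of the given immersion. We show
that the continuation $M$ is isometric to $\R^{2n}$.

\emph{Step 1: every space in $\cC$ is smooth.}
Otherwise $\cC$ contains a non-Euclidean metric cone. Choose one of the
form $\R^k\times C(\Sigma)$ with $k$ maximal, and let $o$ be the vertex of
$C(\Sigma)$. At a point outside $\R^k\times\{o\}$, every tangent cone
splits off $\R^{k+1}$, and is Euclidean by maximality. So the singular set
is exactly $\R^k\times\{o\}$. By (L3), $\Sigma$ is a closed smooth
manifold of dimension at least three. It is connected, since otherwise
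$C(\Sigma)$ would contain a line. It is not the unit sphere, since the
cone is not Euclidean.

The regular set $V=\R^k\times(C(\Sigma)\setminus\{o\})$ is a smooth limit
of $M$. Its second factor has no nonzero parallel vector field $U$.
Indeed, $\langle U,r\partial_r\rangle$ would have gradient $U$, so it
would be a nonzero harmonic function of degree one, contrary to (O). The
parallel fields on $V$ therefore span the factor $\R^k$, and $J_V$
preserves both factors. Hence $V=\C^m\times C^\circ$, where $C^\circ$ is a
Ricci-flat K\"ahler cone of complex dimension at least two.
Proposition~\ref{prop:reeb} gives a short Reeb orbit, which contradicts
Proposition~\ref{prop:period}(i).

\emph{Step 2: a space $X\in\cC$ with Euclidean volume growth is $\R^{2n}$.}
A tangent cone at infinity of $X$ is a metric cone in $\cC$. It is smooth
by Step~1, hence Euclidean. By (L1), $X$ has asymptotic volume ratio one.
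The equality case of the Bishop--Gromov inequality gives $X=\R^{2n}$.

\emph{Step 3: reduction to a compact factor.}
Suppose that $M$ is not $\R^{2n}$. Among the spaces in $\cC$ other than
$\R^{2n}$, choose $X=\R^k\times X'$ with $k$ maximal. By Step~1 and
Proposition~\ref{prop:compact}, $X'$ is noncompact. Let $\gamma$ be a
unit-speed ray in $X'$, and put $x_i=(0,\gamma(i))$.

Write $v(x,r)$ for the volume of $B(x,r)\subset X$ divided by that of a
Euclidean ball of radius $r$. By Step~2, $v(x,r)$ decreases from $1$ to
$0$ as $r$ runs over $(0,\infty)$. Choose $r_i$ with $v(x_i,r_i)=1/2$.
For each $\delta>0$, the inclusion
$B(x_i,\delta i)\subset B(x_0,(1+\delta)i)$ shows that
$v(x_i,\delta i)\to0$. Hence $r_i/i\to0$.

By (L1), a subsequence of $(X,r_i^{-2}g_X,x_i)$ converges to a space
$\R^k\times X''$ in $\cC$. Its unit ball has half the Euclidean volume, so
it is not $\R^{2n}$. Since $r_i/i\to0$, the rescaled rays converge to a
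line in $X''$. The limit therefore splits off $\R^{k+1}$, contrary to the
choice of $k$.

We conclude that $M$ is flat $\C^n$. The metric on $W$ is then flat on an
open set, and hence everywhere by analyticity. By (C3), the given
immersion agrees locally with \eqref{eq:fock} up to a unitary map of
spans. The span of \eqref{eq:fock} is infinite-dimensional, so $N=\infty$.
\end{proof}

\section{Applications}\label{sec:applications}

Theorem~\ref{thm:main} applies to every nonflat Ricci-flat K\"ahler
metric, at every scale and on every open set. We record its form for
bundle metrics, which answers both questions in \cite[Section~6]{Huang}.

\begin{corollary}[Circle-Invariant Bundle Metrics]\label{cor:bundle}
Let $\widetilde\omega$ be a Ricci-flat K\"ahler metric on a connected
neighbourhood of the zero section of a holomorphic vector bundle over $X$.
Assume that it is invariant under the unit scalars near the zero section.
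If a positive multiple of $\widetilde\omega$ is projectively induced on a
nonempty open set, then both $\widetilde\omega$ and its restriction to $X$
are flat.
\end{corollary}

\begin{proof}
The metric is flat by Theorem~\ref{thm:main}. The zero section is the
fixed set of an isometric circle action. It is therefore totally geodesic,
and so it is flat.
\end{proof}

This covers all potentials $\phi(x)+H(x,s)$. In particular, the Ricci-flat
base in the conclusion of \cite[Theorem~1.1]{Huang} is flat.

\begin{corollary}[Positive Einstein Constant]\label{cor:positive}
A K\"ahler--Einstein germ in $\CP^\infty$ with $\lambda>0$ is a germ of an
immersed compact submanifold of a finite-dimensional linear subspace.
Consequently, a K\"ahler--Einstein germ with infinite-dimensional span
either is flat or has $\lambda<0$.
\end{corollary}

\begin{proof}
For $\lambda>0$, the continuation in Theorem~\ref{thm:complete} is compact
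by Myers' theorem, and Lemma~\ref{lem:hulin} applies. The case $\lambda=0$
is Theorem~\ref{thm:main}.
\end{proof}

\section{Further Directions}\label{sec:directions}

By Corollary~\ref{cor:positive}, the case $\lambda>0$ reduces to the
homogeneity conjecture for K\"ahler--Einstein submanifolds of
finite-dimensional projective space \cite[Chapter~4]{LoiZedda18}, which we
do not address. For $\lambda<0$, Theorem~\ref{thm:complete} shows that a
projectively induced germ must continue to a complete metric of bounded
geometry with a single-valued diastasis. It would be interesting to know
which of these metrics are projectively induced after multiplication by a
large constant.

\begin{thebibliography}{GMSY07}
\small

\bibitem[And90]{Anderson} M.~T. Anderson, Convergence and rigidity of
manifolds under Ricci curvature bounds, \emph{Invent. Math.} 102 (1990).

\bibitem[Ang90]{Angenent} S.~B. Angenent, Nonlinear analytic semiflows,
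\emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).

\bibitem[ALL25]{ALL} C. Arezzo, C. Li and A. Loi, \emph{Gromov--Hausdorff
limits and holomorphic isometries}, 2025.

\bibitem[ALPZ26]{ALPZ} C. Arezzo, A. Loi, G. Placini and M. Zedda, Radial
projectively induced canonical K\"ahler metrics: rigidity and
classification, arXiv:2609.08438.

\bibitem[Bur74]{Burns} D. Burns, On rational singularities in dimensions
$>2$, \emph{Math. Ann.} 211 (1974).

\bibitem[Cal53]{Calabi} E. Calabi, Isometric imbedding of complex
manifolds, \emph{Ann. of Math.} 58 (1953).

\bibitem[CC96]{CC96} J. Cheeger and T.~H. Colding, Lower bounds on Ricci
curvature and the almost rigidity of warped products, \emph{Ann. of Math.}
144 (1996).

\bibitem[CC97]{CC97} J. Cheeger and T.~H. Colding, On the structure of
spaces with Ricci curvature bounded below.~I, \emph{J. Differential Geom.}
46 (1997).

\bibitem[CG71]{CG} J. Cheeger and D. Gromoll, The splitting theorem for
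manifolds of nonnegative Ricci curvature, \emph{J. Differential Geom.} 6
(1971).

\bibitem[CN15]{CN} J. Cheeger and A. Naber, Regularity of Einstein
manifolds and the codimension 4 conjecture, \emph{Ann. of Math.} 182
(2015).

\bibitem[Col97]{Colding} T.~H. Colding, Ricci curvature and volume
convergence, \emph{Ann. of Math.} 145 (1997).

\bibitem[CS18]{CS} T.~C. Collins and G. Sz\'ekelyhidi, K-semistability for
irregular Sasakian manifolds, \emph{J. Differential Geom.} 109 (2018).

\bibitem[GMSY07]{GMSY} J.~P. Gauntlett, D. Martelli, J. Sparks and S.-T.
Yau, Obstructions to the existence of Sasaki--Einstein metrics,
\emph{Comm. Math. Phys.} 273 (2007).

\bibitem[GIT19]{GIT} D.~V. Gorbachev, V.~I. Ivanov and S.~Yu. Tikhonov,
Uncertainty principles for eventually constant sign bandlimited functions,
arXiv:1904.11328.

\bibitem[Hua26]{Huang} S. Huang, Projective rigidity of $U(k)$-radial
Ricci-flat K\"ahler metrics, arXiv preprint, September 2026; version dated
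November 3, 2026.

\bibitem[Hul96]{Hulin96} D. Hulin, Sous-vari\'et\'es complexes d'Einstein
de l'espace projectif, \emph{Bull. Soc. Math. France} 124 (1996).

\bibitem[Hul00]{Hulin00} D. Hulin, K\"ahler--Einstein metrics and
projective embeddings, \emph{J. Geom. Anal.} 10 (2000).

\bibitem[KO73]{KO} S. Kobayashi and T. Ochiai, Characterizations of
complex projective spaces and hyperquadrics, \emph{J. Math. Kyoto Univ.}
13 (1973).

\bibitem[Kod63]{Kodaira} K. Kodaira, On stability of compact submanifolds
of complex manifolds, \emph{Amer. J. Math.} 85 (1963).

\bibitem[Lau72]{Laufer} H.~B. Laufer, On rational singularities,
\emph{Amer. J. Math.} 94 (1972).

\bibitem[LiZ24]{LZ1} C. Li and Z. Zhou, K\"ahler compactification of
$\C^n$ and Reeb dynamics, arXiv:2409.10275.

\bibitem[LiZ25]{LZ2} C. Li and Z. Zhou, Minimal log discrepancy and
orbifold curves, preprint, 2025.

\bibitem[LSZ18]{LSZ} A. Loi, F. Salis and F. Zuddas, Two conjectures on
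Ricci-flat K\"ahler metrics, \emph{Math. Z.} 290 (2018); arXiv:1705.03908.

\bibitem[LZ11]{LoiZedda11} A. Loi and M. Zedda, K\"ahler--Einstein
submanifolds of the infinite dimensional projective space, \emph{Math.
Ann.} 350 (2011).

\bibitem[LZ18]{LoiZedda18} A. Loi and M. Zedda, \emph{K\"ahler Immersions
of K\"ahler Manifolds into Complex Space Forms}, Lecture Notes of the
Unione Matematica Italiana, Springer, 2018.

\bibitem[LZZ21]{LZZ} A. Loi, M. Zedda and F. Zuddas, Ricci flat Calabi's
metric is not projectively induced, \emph{Tohoku Math. J.} 73 (2021);
arXiv:1912.05223.

\bibitem[MTZ24]{MTZ} S. Marini, N. Tardini and M. Zedda, \emph{Projectively
induced K\"ahler cones over regular Sasakian manifolds}, 2024.

\bibitem[MSY08]{MSY} D. Martelli, J. Sparks and S.-T. Yau,
Sasaki--Einstein manifolds and volume minimisation, \emph{Comm. Math.
Phys.} 280 (2008).

\bibitem[McL16]{McLean} M. McLean, Reeb orbits and the minimal discrepancy
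of an isolated singularity, \emph{Invent. Math.} 204 (2016);
arXiv:1404.1857.

\bibitem[NW63]{NW} A. Nijenhuis and W.~B. Woolf, Some integration problems
in almost-complex and complex manifolds, \emph{Ann. of Math.} 77 (1963).

\bibitem[Oba62]{Obata} M. Obata, Certain conditions for a Riemannian
manifold to be isometric with a sphere, \emph{J. Math. Soc. Japan} 14
(1962).

\bibitem[Per02]{Perelman} G. Perelman, The entropy formula for the Ricci
flow and its geometric applications, arXiv:math/0211159.

\bibitem[Sal26]{Salis} F. Salis, A local symmetry forces positivity for
projectively induced K\"ahler--Einstein metrics, arXiv:2611.27345.

\bibitem[SZ91]{SZ} J. Sj\"ostrand and M. Zworski, Complex scaling and the
distribution of scattering poles, \emph{J. Amer. Math. Soc.} 4 (1991).

\bibitem[Sta78]{Stanley} R.~P. Stanley, Hilbert functions of graded
algebras, \emph{Adv. Math.} 28 (1978).

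\bibitem[Tsu75]{Tsuno} Y. Tsuno, On the prolongation of local holomorphic
solutions of nonlinear partial differential equations, \emph{J. Math. Soc.
Japan} 27 (1975).

\bibitem[vC11]{vC} C. van Coevering, Examples of asymptotically conical
Ricci-flat K\"ahler manifolds, \emph{Math. Z.} 267 (2011).

\bibitem[Zed19]{Zedda} M. Zedda, Stenzel's Ricci-flat K\"ahler metrics are
not projectively induced, arXiv:1901.03129.

\bibitem[Zer71]{Zerner} M. Zerner, Domaines d'holomorphie des fonctions
v\'erifiant une \'equation aux d\'eriv\'ees partielles, \emph{C. R. Acad.
Sci. Paris} 272 (1971).

\end{thebibliography}

\end{document}
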